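# Nilpotent elements in Green rings via quiver representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Green ring of an elementary abelian 2-group of order at least 8 has nonzero nilpotent elements in characteristic 2. This completes the classification of finite groups whose Green ring is reduced: the Sylow subgroup must be cyclic or a Klein four group. More strongly, for every finite group of wild representation type in characteristic $p$, and over every field of that characteristic, the Green ring has nilpotent elements of every index. The proof pushes quiver representations forward to modules and uses a projection formula for the pointwise tensor product.

## 1. Introduction

Let $G$ be a finite group and $k$ a field of characteristic $p>0$. The *Green ring* $a(kG)$ is the free abelian group on the finite-dimensional indecomposable $kG$-modules, with multiplication given by $\otimes_k$. An element $x$ has *index* $n$ if $x^n=0\ne x^{n-1}$. The semisimplicity problem, which goes back to Green [Gr], asks when $a(kG)$ has nonzero nilpotent elements.

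### Previous results

- The ring is reduced if the Sylow $p$-subgroups are cyclic (Green [Gr], O'Reilly [OR]), or if $p=2$ and they are Klein four groups (Conlon [Co]).
- Zemanek [Z1, Z2] found nilpotent elements for noncyclic Sylow subgroups when $p$ is odd, and for certain groups when $p=2$.
- Benson and Carlson [BC] gave a general cohomological construction from periodic modules $L\not\cong\Omega L$. It gives nothing for elementary abelian 2-groups, whose periodic modules all have period one. To my knowledge the problem has remained open for $(\mathbb Z/2)^r$, for every $r\ge3$.
- Hindman [Hi] constructed an element of index 3 for $\mathbb Z/3\times\mathbb Z/3$, which he describes as apparently the first such element in odd characteristic. For characteristic 2 see also Heldner [He]. I have not been able to consult [He], and I claim no priority for individual 2-groups of exponent greater than 2.

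### New results

**Theorem A.** *Suppose that the Sylow $p$-subgroups of $G$ are not cyclic and, if $p=2$, not Klein four, dihedral, semidihedral or generalized quaternion. Then, for every field $k$ of characteristic $p$ and every $n\geq2$, the ring $a(kG)$ has a nilpotent element of index exactly $n$.*

The hypothesis says exactly that $G$ has wild representation type [B, I, §4.4]. It includes $(\mathbb Z/2)^r$ for $r\ge3$, which gives the missing case of the following classification.

**Theorem B.** *For any field $k$ of characteristic $p$, the ring $a(kG)$ is reduced if and only if the Sylow $p$-subgroups of $G$ are cyclic, or $p=2$ and they are Klein four groups.*

Benson [B2] proved that the Jacobson radical of $\mathbb C\otimes a(kG)$ equals its nilradical. Let $\hat a(kG)$ be his Banach completion, for the norm $\|\sum c_i[M_i]\|=\sum|c_i|\dim M_i$, where the $M_i$ are distinct indecomposables.

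**Corollary C.** *For $G$ as in Theorem A, the Jacobson radical of $\hat a(kG)$ contains elements that are not nilpotent.*

### Method

Kinser [K] studies the representation ring of a quiver under the pointwise tensor product. He pulls representations back to auxiliary quivers over the given one, uses the projection formula $c_*\mathbf 1\otimes V\cong c_*c^*V$ to transport nilpotence between representation rings, and detects elements by rank functors. In his last section he detects them by monodromy around a cycle.

We borrow the setting of quiver representations under the pointwise tensor product, and our argument resembles his, with a push-forward $X$ that takes values in $kG$-modules. Pulling back to an auxiliary quiver gives the projection formula
$$X(V)\otimes X(W)\cong X(V\otimes W)\otimes X(\mathbf 1)$$
modulo projectives. This transports nilpotent elements from the representation ring of a free group. A functor that sees monodromy then shows that enough of their products survive.

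Gluing modules by scalar cocycles on the support variety was used to construct endotrivial modules in [BF, BBC]. Our construction glues by matrices. The case $(\mathbb Z/2)^r$ does not need Section 5.

### Conventions

Modules are finite-dimensional. We identify $\operatorname{stmod}(kG)$ with $D^b(kG)$ modulo perfect complexes. The shift is $[1]=\Omega^{-1}$, and $\operatorname{fib}(f)=\operatorname{cone}(f)[-1]$.

We use the standard properties of supports in $\operatorname{Proj}H^*(G,k)$ from [B, II, Ch. 5]. In particular, the support of a tensor product is the intersection of the supports, and a module has empty support exactly when it is projective. So there are no nonzero stable maps between modules with disjoint supports.

Extension of scalars is injective on Green rings, by the Noether–Deuring theorem. We also use the following fact, which holds because projective modules for a $p$-group are free:

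**(1.1)** For a $p$-group, an element of the Green ring that has dimension zero and vanishes modulo projectives is zero.

## 2. From quiver representations to modules

Let $\Gamma$ be a finite connected graph without loops or multiple edges. Label the two ends of each edge $e$ as $t(e)$ and $h(e)$. Let $Q$ be the quiver whose vertices are the vertices and the edges of $\Gamma$, with an arrow $a\to e$ whenever $a\in e$.

A representation $V$ of $Q$ consists of vector spaces $V_a,V_e$ and maps $V_{ea}:V_a\to V_e$. Tensor products are taken pointwise, with unit $\mathbf 1$. Call $V$ a *local system* if all $V_{ea}$ are invertible. Its *rank* is the common dimension of its spaces. Fix a vertex $o$ of $\Gamma$. Monodromy identifies local systems, compatibly with tensor products, with representations of the free group $\pi=\pi_1(\Gamma,o)$.

A *diagram* on $\Gamma$ consists of $kG$-modules $D_a,D_e$ and homomorphisms $f_{ea}:D_a\to D_e$ for $a\in e$. It defines a complex in cohomological degrees $0,1$:
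$$X(V)=\Big(\bigoplus_a D_a\otimes V_a\xrightarrow{\ (f_{ea}\otimes V_{ea})\ }\bigoplus_eD_e\otimes V_e\Big).$$
Consider two conditions on the diagram.

**(A1)** $D_e\otimes D_{e'}$ is projective for distinct edges $e,e'$.

**(A2)** $f_{e,h(e)}\otimes D_c$ is stably zero for every edge $e$ and every vertex $c\notin e$.

**Proposition 2.1 (projection formula).** *Assume* (A1) *and* (A2). *For local systems $V,W$ there is an isomorphism in $\operatorname{stmod}(kG)$*
$$X(V)\otimes X(W)\cong X(V\otimes W)\otimes X(\mathbf 1).$$

*Proof.* The complex $X(V)\otimes X(W)$ has a term $D_u\otimes D_v\otimes V_u\otimes W_v$ for each pair $(u,v)$ of vertices of $Q$. Its differential has a component for each arrow $(a,v)\to(e,v)$ or $(u,a)\to(u,e)$ of the product quiver. We simplify it in two steps.

First, the terms $(e,e')$ with $e\ne e'$ form a subcomplex of projectives, by (A1). Factor it out.

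The differential now vanishes on the terms $(e,c)$ and $(c,e)$ with $c\notin e$. Let $T$ be their direct sum, and let $Y$ be the quotient complex by $T[-1]$. Our complex is the fibre of a chain map $Y\to Y^0\to T$. By (A2), deleting the components
$$(h(e),c)\to(e,c),\qquad(c,h(e))\to(c,e)\qquad(c\notin e)$$
does not change this map in the stable category. So it does not change the stable isomorphism class of the fibre.

Let $Q'$ be the product quiver with these vertices and arrows removed. The two projections $p_1,p_2:Q'\to Q$ send arrows to arrows or to trivial paths. The simplified complex is determined up to isomorphism by the representation $p_1^*V\otimes p_2^*W$ of $Q'$. It therefore suffices to show that $p_2^*W\cong p_1^*W$, since then
$$p_1^*V\otimes p_2^*W\cong p_1^*(V\otimes W)\otimes p_2^*\mathbf 1.$$

We need isomorphisms $\tau_{uv}:W_v\to W_u$ commuting with the arrows of $Q'$. If $u,v\in\{t(e),e,h(e)\}$, put $\tau_{uv}=W_{eu}^{-1}W_{ev}$, where $W_{ee}=1$. As $\Gamma$ has no multiple edges, the definitions for different edges overlap only at pairs $(a,a)$, where they all give the identity. For distinct nonadjacent vertices $a,b$, choose any isomorphism $\tau_{ab}$.

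The only arrows not yet accounted for end at the vertices $(e,c)$ and $(c,e)$ with $c\notin e$. Each such vertex meets exactly one arrow of $Q'$, and that arrow determines $\tau$ there. ∎

By induction,
$$X(V_1)\otimes\dots\otimes X(V_n)\cong X(V_1\otimes\dots\otimes V_n)\otimes X(\mathbf 1)^{\otimes(n-1)}.\tag{2.1}$$

Our third condition says that monodromy can be detected.

**(A3)** There are a field $F\supseteq k$ and an additive functor $\xi$ from $\operatorname{stmod}(kG)$ to $F$-vector spaces with $\dim_F\xi(M)\le2\dim_kM$. For each local system $V$ there are $F$-linear maps
$$V_o\otimes F\xrightarrow{i_V}\xi X(V)\xrightarrow{r_V}V_o\otimes F,\qquad r_Vi_V=1,$$
such that $r_W\,\xi(\varphi)\,i_V\in\operatorname{Hom}_\pi(V_o,W_o)\otimes F$ for every stable map $\varphi:X(V)\to X(W)$.

**Lemma 2.2.** *Assume* (A3). *Let $V_1,\dots,V_s$ be pairwise nonisomorphic indecomposable local systems. If each $X(V_j)$ is a stable direct summand of a module $Z$, then $\sum_j\operatorname{rank}V_j\le2\dim Z$.*

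*Proof.* Choose $\alpha_j:X(V_j)\to Z$ and $\beta_j:Z\to X(V_j)$ with $\beta_j\alpha_j=1$. The block matrix $\big(r_{V_l}\,\xi(\beta_l\alpha_j)\,i_{V_j}\big)_{l,j}$ factors through $\xi(Z)$. Its diagonal blocks are identities. Its other blocks lie in the nilpotent ideal $\operatorname{rad}\operatorname{End}_\pi(\bigoplus V_j)\otimes F$. So it is invertible, and its size is at most $\dim_F\xi(Z)$. ∎

Call a $p$-group *good* if, over $\overline{\mathbb F}_p$, it has diagrams satisfying (A1)–(A3) with $\pi$ of arbitrarily large rank.

## 3. Transporting nilpotent elements

**Lemma 3.1.** *Let $H\le G$. Induction takes nilpotent elements of $a(kH)$ to nilpotent elements of $a(kG)$. If $a(kH)$ is not reduced, neither is $a(kG)$.*

*Proof.* Suppose $x^t=0$. By Mackey's formula, $(\operatorname{Ind}x)^j$ is a sum over orbits of $j$-tuples of cosets $g_iH$. Each term is induced from the product of the restrictions of the conjugates ${}^{g_i}x$. If $j>(t-1)[G:H]$, some coset occurs $t$ times, so every term vanishes.

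Now let $x\ne0$. A module $M$ is determined by the numbers $\dim\operatorname{Hom}(Y,M)$ [Au]. So, extending linearly, there is a $Y$ with $\dim\operatorname{Hom}_H(Y,x)\ne0$. This number equals $\dim\operatorname{Hom}_G(k,\operatorname{Ind}([Y^*]x))$. Hence $\operatorname{Ind}([Y^*]x)$ is nonzero and nilpotent. ∎

Our starting elements come from the construction of Benson and Carlson [BC]. We include a proof in order to have them over the prime field.

Let $(H,H')$ be $(\mathbb Z/p^2\times\mathbb Z/p^2,\ 0\times\mathbb Z/p^2)$ or, for $p=2$, one of $(D_8,\mathbb Z/4)$ and $(Q_8,\mathbb Z/4)$. Let $g$ generate $H/H'$. Over $k=\mathbb F_p$ put
$$K=\operatorname{fib}\big(g-1:k[H/H']\to k[H/H']\big).$$
There is a triangle $k\to K\to k[-1]\xrightarrow{\zeta}k[1]$, where $\zeta$ is inflated from a generator of $H^2(H/H',k)$.

**Lemma 3.2.** *In $\operatorname{stmod}(kH)$ the following hold.*

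1. $K\otimes K\cong K\oplus K[-1]$.
2. $K[4]\cong K$, *and* $K[2]\cong K$ *if* $H\ne Q_8$.
3. $K\oplus K[2]\not\cong K[1]\oplus K[3]$.

*Consequently $a(\mathbb F_pH)$ is not reduced.*

*Proof.* (1) Let $K_0$ be the complex $K$ with trivial action. The standard isomorphism $k[H/H']\otimes K\cong k[H/H']\otimes K_0$ turns $g\otimes1$ into $g\otimes g^{-1}$. On $K_0$ the map $g^{-1}$ is homotopic to the identity, since it is the identity on cohomology. Thus $K\otimes K\cong K\otimes K_0\cong K\oplus K[-1]$.

(2) There is a cohomology class of degree 2 (degree 4 for $Q_8$) with nonzero restriction to $H'$. It acts stably invertibly on $k[H/H']$, hence on $K$.

(3) Over $H'$ we have $K\cong k\oplus k[-1]$ and $k\not\cong k[1]$. An isomorphism as in (3) would therefore give a composite
$$\theta:k\to K\to K[j]\to k[j-1],\qquad j\in\{1,3\},$$
with nonzero restriction to $H'$. The triangle gives $\zeta\theta=0$.

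For $H\ne Q_8$ this is impossible, because $\zeta$ is not a zero divisor in $H^*(H,k)$. (For $D_8$, it is $(a+b)^2\in k[a,b,w]/(ab)$.) For $Q_8$ we have $\zeta\ne0$, which excludes $j=1$. Also $H^2(Q_8,k)$ is spanned by products of degree one classes, which restrict to zero on $\mathbb Z/4$. This excludes $j=3$.

Modulo projectives, $x=\sum_{i=0}^3(-1)^i[K[i]]$ is nonzero by (3). By (1) and (2) it satisfies $[K]x=0$, and so $x^2=0$. Modules representing shifts of $K$ have dimension divisible by $|H|$. So $x$ lifts to an element of dimension zero, and (1.1) applies. ∎

**Lemma 3.3.** *For every $N$, the free group of rank three has $N$ pairwise nonisomorphic absolutely indecomposable representations over $\mathbb F_p$, all of the same dimension, whose pairwise differences are nilpotent in its representation ring.*

*Proof.* Take $H=\mathbb Z/p^2\times\mathbb Z/p^2$. Let $L_0$ be the module without projective summands that represents $K$, and put $L_1=\Omega L_0$. By Lemma 3.2, $L_0\not\cong L_1$.

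Over any extension field, a nonzero summand of $L_0$ is supported at the single point coming from $H'$. So its dimension is divisible by $p$, and its restriction to $H'$ is not projective. That restriction must then be stably all of $k\oplus k[-1]$. Hence $L_0$ and $L_1$ are absolutely indecomposable.

The map $g-1$ is zero on the one-dimensional spaces $\hat H^i(H,k[H/H'])$. So $L_0/\operatorname{rad}L_0=\hat H^{-1}(H,K)$ has dimension two, and $\dim L_0+\dim L_1=2|H|$. Both dimensions are positive multiples of $|H|$, so they are equal. Lemma 3.2 and (1.1) now give
$$L_0\otimes L_0\cong L_0\otimes L_1\cong L_1\otimes L_1.\tag{3.1}$$

Let $m$ be a power of $p$. The $2^m$ modules $L_{\epsilon_1}\boxtimes\dots\boxtimes L_{\epsilon_m}$ for $H^m$ are absolutely indecomposable and pairwise nonisomorphic. Changing one coordinate at a time and using (3.1) shows that their differences are nilpotent.

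Induce them to $H\wr\mathbb Z/m$, a $p$-group with three generators. They remain absolutely indecomposable by Green's indecomposability theorem [B, I, §3.13], and their differences remain nilpotent by Lemma 3.1. Restricting back to $H^m$ shows that at least $2^m/m$ isomorphism classes occur. Take $m$ large. ∎

**Proposition 3.4.** *If a good $p$-group $P$ is a quotient of a subgroup $S$ of $G$, then the nilradical $\mathfrak n$ of $a(\mathbb F_pG)$ is not a nilpotent ideal.*

*Proof.* Suppose $\mathfrak n^n=0$, with $n\geq2$. Work over $k=\overline{\mathbb F}_p$. Fix a diagram for $P$ satisfying (A1)–(A3), with $\pi$ of rank at least $3n$. It is defined over some finite field $\mathbb F_{p^\delta}$.

*Step 1: maps that preserve nilpotence.* Choose surjections $F_e\to D_e$ from free modules, defined over $\mathbb F_{p^\delta}$, and put
$$M(V)=\ker\Big(\bigoplus_aD_a\otimes V_a\oplus\bigoplus_eF_e\otimes V_e\to\bigoplus_eD_e\otimes V_e\Big).$$
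This module represents $X(V)$, is additive in $V$, and has dimension $c\cdot\operatorname{rank}V$ for a constant $c$. For a virtual local system $y$, formula (2.1) gives $M(y)^j=M(y^j)M(\mathbf 1)^{j-1}$ modulo projectives. A nilpotent $y$ has rank zero, so $M(y)$ is nilpotent by (1.1).

Put
$$T(V)=\operatorname{Ind}_S^G\operatorname{Inf}_P^S\bigoplus_{i=0}^{\delta-1}M(V)^{(i)},$$
where $(i)$ denotes the $i$-th Frobenius twist. By Lemma 3.1, $T$ also preserves nilpotence. If $V$ is defined over $\mathbb F_p$, then so is $T(V)$.

*Step 2: many summands in a small module.* Fix $N$, and take $N$ representations as in Lemma 3.3, of dimension $d$. Map $\pi$ onto the direct product of $n$ free groups of rank three. Let $V_{l,i}$ be the $i$-th representation, pulled back from the $l$-th factor. For $\mathbf i\in\{1,\dots,N\}^n$ put
$$V_{\mathbf i}=\bigotimes_lV_{l,i_l},\qquad T_{\mathbf i}=\bigotimes_lT(V_{l,i_l}).$$
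The $V_{\mathbf i}$ are external products of absolutely indecomposable representations. So they are indecomposable and pairwise nonisomorphic, and they have rank $d^n$.

Let $J$ be the set of tuples with some coordinate equal to 1, so that $|J|\le nN^{n-1}$. Since $\mathfrak n^n=0$,
$$\prod_{l=1}^n\big([T(V_{l,i_l})]-[T(V_{l,1})]\big)=0.$$
Expanding this for $\mathbf i\notin J$ and applying Krull–Schmidt shows that every $T_{\mathbf i}$ is a summand of $\bigoplus_{\mathbf j\in J}T_{\mathbf j}$.

Restrict this sum to $S$ and take fixed points under $\ker(S\to P)$. We obtain a $kP$-module $Z_0$ that has every $\bigotimes_lM(V_{l,i_l})$ as a summand, and
$$\dim Z_0\le nN^{n-1}\big([G:S]\,\delta cd\big)^n.$$
Put $Y=M(\mathbf 1)^{\otimes(n-1)}$. By (2.1), every $X(V_{\mathbf i})\otimes Y$ is a stable summand of $Z_0$.

*Step 3: removing $Y$.* Any object $A$ is a summand of $A\otimes A\otimes A^*$, hence of $A^{\otimes n}\otimes(A^*)^{\otimes(n-1)}$. For $A=X(V_{\mathbf i})$, formula (2.1) shows that the latter object has $Y$ as a tensor factor. The evaluation map $Y\otimes Y^*\to k$ splits after tensoring with $Y$, so it splits after tensoring with $A$. Thus $A$ is a stable summand of $A\otimes Y\otimes Y^*$, and hence of $Z_0\otimes Y^*$.

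Lemma 2.2 now gives
$$N^nd^n\le2\dim Y\cdot nN^{n-1}\big([G:S]\,\delta cd\big)^n.$$
So $N\le2n\dim Y\,([G:S]\delta c)^n$. The right side does not depend on $N$, which is a contradiction. ∎

## 4. The elementary abelian group of order eight

**Proposition 4.1.** *The group $G=(\mathbb Z/2)^3$ is good.*

*Proof.* Let $k=\overline{\mathbb F}_2$ and $R=H^*(G,k)=k[v_1,v_2,v_3]$. Let $\Gamma$ be any graph as in Section 2. For its vertices choose linear forms $\ell_a\in R$ such that any three or fewer are linearly independent. Let $D_a$ be the extension
$$0\to k\to D_a\to k\to0$$
with class $\ell_a$. Its support is the line $\mathbb L_a=\{\ell_a=0\}\subset\mathbb P^2$. For $e=\{a,b\}$ put $D_e=D_a\otimes D_b$, with $f_{ea}$ and $f_{eb}$ induced by the inclusions of $k$. No three of the lines meet, so $D_a\otimes D_b\otimes D_c$ is projective for distinct $a,b,c$. This gives (A1) and (A2).

Let $\mathcal H(M)$ be the coherent sheaf on $\mathbb P^2$ associated with $H^*(G,M)$. This is a cohomological functor on the stable category. The long exact sequences give
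$$H^*(G,D_a)=R/(\ell_a),\qquad H^*(G,D_e)=R/(\ell_a,\ell_b),$$
and $f_{ea}$ induces the quotient map. The points $x_e=\mathbb L_a\cap\mathbb L_b$ are distinct. So for a local system $V$ the map on the right below is onto, and we have an exact sequence
$$0\to\mathcal HX(V)\to\bigoplus_a\mathcal O_{\mathbb L_a}\otimes V_a\to\bigoplus_e\mathcal O_{x_e}\otimes V_e\to0.$$

The projection $\mathcal HX(V)\to\mathcal O_{\mathbb L_a}\otimes V_a$ is onto, because all maps of $V$ are invertible. Its kernel is the largest coherent subsheaf whose support does not contain $\mathbb L_a$. A stable map $\varphi:X(V)\to X(W)$ therefore induces, functorially, maps
$$\mathcal O_{\mathbb L_a}\otimes V_a\to\mathcal O_{\mathbb L_a}\otimes W_a.$$
Since $\mathbb L_a$ is a projective line, these are constant linear maps $\varphi_a:V_a\to W_a$.

At $x_e$, the image of $\mathcal HX(V)$ in $V_a\oplus V_b$ is the graph of $V_{eb}^{-1}V_{ea}$. Hence $\varphi_bV_{eb}^{-1}V_{ea}=W_{eb}^{-1}W_{ea}\varphi_a$, and so $\varphi_o$ is $\pi$-equivariant.

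Let $F$ be the function field of $\mathbb L_o$, and let $\xi(M)$ be the fibre of $\mathcal H(M)$ at the generic point of $\mathbb L_o$. Then $\xi X(V)=V_o\otimes F$ and $\xi(\varphi)=\varphi_o\otimes1$. The local ring of $\mathbb P^2$ at this point is a discrete valuation ring. Induction on a composition series of $M$ therefore shows that the stalk of $\mathcal H(M)$ needs at most $\dim M$ generators. This proves (A3). ∎

**Example 4.2.** Take for $\Gamma$ the complete graph on four vertices, with forms $v_1,v_2,v_3,v_1+v_2+v_3$. The diagram then consists of permutation modules over $\mathbb F_2$. Pull $L_0,L_1$ back along a surjection $\pi\to\mathbb Z/4\times\mathbb Z/4$, and put $M_i=M(L_i)$ as in Proposition 3.4.

Functoriality of $\varphi\mapsto\varphi_o$ gives $M_0\not\cong M_1$. On the other hand, Proposition 2.1, (3.1) and (1.1) give
$$M_0\otimes M_0\cong M_0\otimes M_1\cong M_1\otimes M_1.$$
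So $[M_0]-[M_1]$ is a nonzero element of square zero in $a(\mathbb F_2[(\mathbb Z/2)^3])$.

## 5. Groups of rank two

Let $k=\overline{\mathbb F}_p$ and $G=C\times B$, where $C=\mathbb Z/q$ and $B=\mathbb Z/p$. Here $q=p$ if $p$ is odd, and $q=4$ if $p=2$.

**Proposition 5.1.** *The group $G$ is good.*

The support variety is now a single line, so we cannot obtain (A2) from disjoint supports as before. We use special complexes over $kC$ instead.

### 5.1. Complexes over the cyclic group

Write $\Lambda=kC=k[x]/(x^q)$ and $\nu=x^{q-1}$. Since $q\ge3$, we have $\nu\in x^2\Lambda$, $k\not\cong\Omega k$, and
$$\hat H^*(C,k)=k[z^{\pm1},u]/(u^2),\qquad|z|=2,\quad|u|=1.$$

For $m\ge1$ and $i\ge1$, put $b_i=x$ if $i$ is odd and $i\ne2m+1$, and put $b_i=\nu$ otherwise. Let $P_m$ be the complex with $\Lambda$ in homological degrees $0,\dots,2m+1$ and differentials $d_i=b_i$.

The inclusions $1\mapsto\nu$ into the two end terms are chain maps
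$$\alpha_m:k\to P_m,\qquad\beta_m:k[2m+1]\to P_m.$$
Put
$$N_m=\operatorname{fib}\big((\alpha_m,\beta_m):k\oplus k[2m+1]\to P_m\big)\in D^b(kC).$$
The *structure map* $N_m\to k\oplus k[2m+1]$ is an isomorphism in $\operatorname{stmod}(kC)$. So each $\varphi\in\operatorname{Ext}^j_C(N_m,N_m)=\operatorname{Hom}_{D^b}(N_m,N_m[j])$ gives a $2\times2$ matrix. Denote its diagonal entries by $\varphi',\varphi''\in\hat H^j(C,k)$.

**Lemma 5.2.**

1. *If $j$ is negative and even, then $\varphi'=\varphi''=0$.*
2. *If $j=0$, then $\varphi'=\varphi''$.*
3. *Some $\psi\in\operatorname{Ext}_C^{-1}(N_m,N_m)$ has stable image $uz^{-1}\cdot1_{N_m}$.*
4. *In $D^b(kC)$ we have $\alpha_m=\iota\circ(uz^{m-1})$ for a map $\iota:k[2m-1]\to P_m$ with $\iota\circ z^m=0$.*

*Proof.* (1) For a map of even degree, the off-diagonal entries have odd degree. Products of two odd classes vanish, so $\varphi\mapsto\varphi'$ and $\varphi\mapsto\varphi''$ are multiplicative in even degrees. They take values in the domain $k[z^{\pm1}]$. A self-map of negative degree of a bounded complex is nilpotent, so both entries vanish.

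(2) Replace both copies of $k$ by their minimal free resolutions. After adjusting signs, $N_m[1]$ becomes the free complex with basis $v_i$ $(i\ge0)$ and $v_i'$ $(i\ge1)$, in homological degree $i$, and
$$dv_i=b_iv_{i-1},\qquad dv'_i=a_iv'_{i-1},\qquad v'_0:=v_0.$$
Here $a_i=\nu$ for odd $i$ and $a_i=x$ for even $i$. Represent $\varphi$ by a chain map
$$v_0\mapsto s_0v_0,\qquad v_i\mapsto s_iv_i+t_iv_i',\qquad v'_i\mapsto r_iv_i+w_iv'_i,$$
with coefficients in $\Lambda$. In degree one, the chain map equations are
$$xs_1+\nu t_1=xs_0,\qquad xr_1=\nu(s_0-w_1).$$
For $i\ge2$ they include
$$b_is_i=b_is_{i-1},\qquad a_iw_i=a_iw_{i-1},\qquad b_ir_i=a_ir_{i-1}.$$
Thus $s_i\equiv s_0$ and $w_i\equiv w_1$ modulo $x$ for all $i$.

For $2\le i\le2m+1$ we have $a_i=b_{i-1}$, so
$$\nu r_{2m+1}=b_1r_1=\nu(s_0-w_1).$$
For $i=2m+2$ we get $\nu r_{2m+2}=xr_{2m+1}$. Since $\nu\in x^2\Lambda$, the element $r_{2m+1}$ is not a unit. Hence $\nu r_{2m+1}=0$, and $s_0\equiv w_1$ modulo $x$.

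For large $i$, the cokernel of $d_{i+1}$ is $k\oplus\Omega k$, with summands generated by $v_i$ and $v_i'$ in some order. It represents a shift of $N_m$ in the stable category. Since $k\not\cong\Omega k$, the diagonal entries of a stable endomorphism do not depend on the chosen decomposition. They are the residues of $s_i$ and $w_i$, which agree.

(3) For a bounded complex $Z$ there is a natural exact sequence of hyper(co)homology groups
$$H^{-1}(C,Z)\to\hat H^{-1}(C,Z)\to H_0(C,Z).$$
Take $Z=N_m^*\otimes N_m$. The class $uz^{-1}\cdot1_{N_m}$ is the image of $uz^{-1}$ under the coevaluation $k\to Z$. So it suffices to show that $H_0(C,k)\to H_0(C,Z)$ is zero. The dual of this map is the trace $\operatorname{End}_{D^b}(N_m)\to k$. The trace can be computed in the stable category, where it is $\varphi'-\varphi''$. This vanishes by (2).

(4) The map $\alpha_m$ factors through the subcomplex $P'\subset P_m$ in degrees $0,\dots,2m-1$. This is a truncated minimal resolution of $k$, so there is a triangle
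$$k[-1]\xrightarrow{z^m}k[2m-1]\to P'\to k.$$
The composite $k\to P'\to k$ is zero. Hence $k\to P'$ factors through an element of $H^{2m-1}(C,k)=k\cdot uz^{m-1}$. Absorb the scalar into $\iota$. ∎

### 5.2. Placing the complexes at different points

Put $R=H^*(G,k)=H^*(C,k)\otimes H^*(B,k)$. Its even part modulo nilpotents is $k[z,\eta]$, with $\eta\in H^2(B,k)$. So supports lie in $\mathbb P^1$. Let $F$ be the function field of $\mathbb P^1$.

For a closed or generic point $\lambda\in\mathbb P^1$, let $\mathcal T_\lambda$ be the Verdier quotient of $\operatorname{stmod}(kG)$ by the objects whose support omits $\lambda$. This is a tensor triangulated category. By central localization [Ba, §3], its graded morphism spaces are obtained from $\widehat{\operatorname{Ext}}{}^*_G$ by inverting the even homogeneous elements of $R$ that do not vanish at $\lambda$.

Write $\mathcal T_{\rm gen}$ for the quotient at the generic point. The ring $\operatorname{End}_{\mathcal T_{\rm gen}}(k)$ is local of length two, with residue field $F$.

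Write $kG=k[x,y]/(x^q,y^p)$. For $\mu\in k$, twist modules by the algebra automorphism
$$x\mapsto x,\qquad y\mapsto y+\mu x^{q/p}.$$
This is an exact autoequivalence fixing $k$. It need not preserve tensor products. It induces an automorphism of $R$, hence of $\mathbb P^1$. It moves supports accordingly, because for a $p$-group the support of $M$ is that of the Yoneda $R$-module $\operatorname{Ext}^*_G(k,M)$. So it induces equivalences between the corresponding categories $\mathcal T_\lambda$.

The inflated module $\Lambda$ is supported at the point $z=0$. Its twist $\Lambda_\mu$ is induced from the subalgebra generated by $y-\mu x^{q/p}$, and $\Lambda_{\mu'}$ is free over that subalgebra when $\mu'\ne\mu$. Thus $\operatorname{Ext}_G^{>0}(\Lambda_\mu,\Lambda_{\mu'})=0$, so the one-point supports of the $\Lambda_\mu$ are pairwise distinct. Call these infinitely many points *admissible*.

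For an admissible point $\lambda$, let
$$I_\lambda:D^b(kC)\to\operatorname{stmod}(kG)$$
be inflation followed by the corresponding twist. This functor is exact, fixes $k$, and takes perfect complexes to objects supported in $\{\lambda\}$. Its composite with the quotient to $\mathcal T_{\rm gen}$ therefore factors through $\operatorname{stmod}(kC)$.

**Lemma 5.3.** *Let $\lambda$ be admissible and put $I=I_\lambda$.*

1. *Let $\chi$ be an endomorphism of $I(N_m)$ in $\mathcal T_\lambda$. View it in $\mathcal T_{\rm gen}$ as an endomorphism of $k\oplus k[2m+1]$. Then the residues in $F$ of its two diagonal entries are regular at $\lambda$ and have the same value there.*
2. *For all large $m$, the map $I(\alpha_m)\otimes I(N_1)$ is zero in $\mathcal T_\lambda$.*

*Proof.* (1) The statement is invariant under twisting, so assume that $\lambda$ is the point $z=0$. Write $\chi=\chi_0/s$, where $s\in R^{2j}$ does not vanish at $\lambda$. Taking $j$ large, we may assume that
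$$\chi_0\in\operatorname{Ext}_G^{2j}(N_m,N_m)=\bigoplus_i\operatorname{Ext}^i_C(N_m,N_m)\otimes H^{2j-i}(B,k).$$
Consider the diagonal entries of the $i$-th component.

- For odd $i$ they are multiples of $u$, hence nilpotent.
- For even $i<0$ they vanish, by Lemma 5.2(1).
- For $i=0$ they are equal, by Lemma 5.2(2).
- For even $i>0$ they lie in $zR$.

So, modulo nilpotents, both diagonal entries of $\chi_0$ lie in $k[z,\eta]$ and are congruent modulo $z$. This proves (1).

(2) Put $N=I(N_1)$, $z_\lambda=I(z)$, $u_\lambda=I(u)$ and $\psi_\lambda=I(\psi)$, with $\psi$ as in Lemma 5.2(3) for $N_1$. In $\mathcal T_{\rm gen}$ we have $N\cong k\oplus k[3]$. A homogeneous cohomology class $r$ acts on $k\oplus k[3]$ as $\operatorname{diag}(r,(-1)^{|r|}r[3])$. This description involves only the shift, so it is preserved by $I$. Therefore
$$z_\lambda\cdot\psi_\lambda-u_\lambda\cdot1_N=0\quad\text{in }\mathcal T_{\rm gen},$$
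where the dot denotes the action of $R$ through the tensor product of $kG$-modules.

In $\mathcal T_\lambda$, the element on the left is thus killed by a non-nilpotent homogeneous element of $R$. The homogeneous localization of $R$ at $\lambda$ has just two homogeneous primes: its nilradical, and the prime of $\lambda$, which contains $z_\lambda$. So the element is killed by a power of $z_\lambda$. For large $m$ we obtain
$$(u_\lambda z_\lambda^{m-1})\otimes N=(z_\lambda^m\otimes N)\circ\psi_\lambda\quad\text{in }\mathcal T_\lambda.$$
Compose with $I(\iota)\otimes N$. By Lemma 5.2(4), the left side becomes $I(\alpha_m)\otimes N$ and the right side becomes zero. ∎

### 5.3. Proof of Proposition 5.1

Let $\Gamma$ be the complete bipartite graph $K_{2,r+1}$, whose fundamental group has rank $r$. Call the vertices in one class *tails* and those in the other *heads*, and define $t(e),h(e)$ accordingly. Take $o$ to be a head.

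Choose distinct admissible points $\lambda_e$, one for each edge, and write $I_e=I_{\lambda_e}$. Choose $m$ so that Lemma 5.3(2) holds at every $\lambda_e$.

For a vertex $c$ put
$$E_c=\operatorname{fib}\Big(k\oplus k[3]\longrightarrow\bigoplus_{e\not\ni c}I_e(P_1)\Big),$$
where the components of the map are $I_e(\alpha_1,\beta_1)$. Let $\rho_c:E_c\to k$ be the first component of the structure map $E_c\to k\oplus k[3]$. Put $n_c=0$ for heads and $n_c=2m+1$ for tails. Define
$$D_c=E_c[n_c],\qquad D_e=I_e(P_m),$$
$$f_{eh}=I_e(\alpha_m)\circ\rho_h,\qquad f_{et}=I_e(\beta_m)\circ\rho_t[2m+1],$$
where $h=h(e)$ and $t=t(e)$. Represent these objects and maps by modules and homomorphisms.

**(A1).** The $D_e$ have pairwise disjoint supports.

**(A2).** Let $c\notin e$. In $\mathcal T_{\lambda_e}$ we have $E_c\cong I_e(N_1)$, so $f_{eh}\otimes D_c$ vanishes there by Lemma 5.3(2). It therefore factors through an object whose support omits $\lambda_e$. Its target is supported in $\{\lambda_e\}$, so it is stably zero.

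**(A3).** For a local system $V$, the structure maps give
$$X(V)\longrightarrow\bigoplus_c\big(k[n_c]\oplus k[n_c+3]\big)\otimes V_c.\tag{5.1}$$
This is an isomorphism in $\mathcal T_{\rm gen}$, and also in $\mathcal T_\lambda$ for every closed point $\lambda$ other than the $\lambda_e$.

Let $\varphi:X(V)\to X(W)$ be a stable map. Take its component $k[n_c]\otimes V_c\to k[n_c]\otimes W_c$ in $\mathcal T_{\rm gen}$ and pass to residues. This gives a matrix of rational functions
$$\varphi_c\in\operatorname{Hom}_k(V_c,W_c)\otimes F,$$
which is regular away from the points $\lambda_e$.

Now fix an edge $e$ with head $h$ and tail $t$. Identify $V_h$ and $V_t$ with $V_e$ through $V_{eh}$ and $V_{et}$. In $\mathcal T_{\lambda_e}$ the objects $I_{e'}(P_1)$ and $I_{e'}(P_m)$ vanish for $e'\ne e$. So the definition of $X(V)$ gives an isomorphism in $\mathcal T_{\lambda_e}$, compatible with the structure maps (5.1):
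$$X(V)\cong\big(I_e(N_m)\otimes V_e\big)\oplus\bigoplus_{c\in e}\big(k[n_c+3]\otimes V_c\big)\oplus\bigoplus_{c\notin e}\big(I_e(N_1)[n_c]\otimes V_c\big).$$
The same holds for $W$. Apply Lemma 5.3(1) to the matrix entries of the diagonal blocks of $\varphi$. The blocks with $c\notin e$ show that these $\varphi_c$ are regular at $\lambda_e$. The first block shows that $\varphi_h$ and $\varphi_t$ are regular at $\lambda_e$, and that
$$W_{eh}\,\varphi_h(\lambda_e)\,V_{eh}^{-1}=W_{et}\,\varphi_t(\lambda_e)\,V_{et}^{-1}.\tag{5.2}$$

Every $\varphi_c$ is therefore regular on all of $\mathbb P^1$, hence constant. The equations (5.2) then show that $\varphi_o\in\operatorname{Hom}_\pi(V_o,W_o)$.

Finally, put
$$\xi(M)=\operatorname{Hom}_{\mathcal T_{\rm gen}}(k,M)\otimes_{\operatorname{End}_{\mathcal T_{\rm gen}}(k)}F.$$
Induction on a composition series shows that $\operatorname{Hom}_{\mathcal T_{\rm gen}}(k,M)$ has length at most $2\dim M$. Hence $\dim_F\xi(M)\le2\dim M$. The summand $k\otimes V_o$ in (5.1) supplies $i_V$ and $r_V$, and $r_W\xi(\varphi)i_V=\varphi_o$. This proves (A3). ∎

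## 6. Proofs of the main results

**Proof of Theorem A.** Let $S$ be a Sylow $p$-subgroup of $G$. If $p$ is odd, then $S$ maps onto $\mathbb Z/p\times\mathbb Z/p$.

For $p=2$, Taussky's theorem says that a nonabelian 2-group with abelianization of order four is dihedral, semidihedral or generalized quaternion [Hu, III.11.9]. So $S/[S,S]$ is noncyclic of order at least eight, and $S$ maps onto $(\mathbb Z/2)^3$ or $\mathbb Z/4\times\mathbb Z/2$.

By Propositions 4.1, 5.1 and 3.4, the nilradical $\mathfrak n$ of $a(\mathbb F_pG)$ is not nilpotent. Suppose that $x^n=0$ for all $x\in\mathfrak n$. Polarization gives $n!\,x_1\cdots x_n=0$ for all $x_i\in\mathfrak n$. The Green ring is torsion-free, so $\mathfrak n^n=0$, a contradiction. Thus indices are unbounded.

Given $n\geq2$, choose $x$ of index $m\ge n(n-1)$, and an integer $j$ with $m/n\le j<m/(n-1)$. Then $x^j$ has index exactly $n$. Extension of scalars to $k$ preserves the index. ∎

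**Proof of Theorem B.** For cyclic and Klein four Sylow subgroups, the Green ring over an algebraically closed field is reduced [Gr, OR, Co]. Its subring $a(kG)$ is then reduced as well.

Dihedral groups of order at least eight and semidihedral groups contain $D_8$, and generalized quaternion groups contain $Q_8$. In these cases Lemmas 3.2 and 3.1 give nonzero nilpotent elements. Theorem A covers all remaining cases. ∎

**Proof of Corollary C.** The Jacobson radical $J$ of $\hat a(kG)$ is a closed subspace containing all nilpotent elements. Suppose that every element of $J$ is nilpotent. By Baire's theorem, some closed set $\{x\in J:x^n=0\}$ has an interior point $x_0$ in $J$. For any $x\in J$, the polynomial $(x_0+tx)^n$ then vanishes for all small $t$, so $x^n=0$. This contradicts Theorem A. ∎

We do not determine which indices occur when the Sylow subgroups are dihedral, semidihedral or generalized quaternion.
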